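# Doubly periodic gravity-capillary water waves of arbitrary genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the free surface of a steady, doubly periodic gravity-capillary wave can have any genus. For arbitrary gravity, positive surface tension, depth and Beltrami constant, including irrotational flow, and for every $N\ge2$, we construct smooth waves of short wavelength whose surface is connected, embedded and of genus $N$ in a minimal period cell. To our knowledge, these are the first steady water waves with handles. In particular, they are overhanging and genuinely three-dimensional. We also show that Crapper's family of capillary waves continues past its self-touching member as a connected set of waves of genus two. The proof inserts catenoidal necks at the contact points of a Crapper wave, either with itself or with a balanced network of spherical drops suspended in its trough.

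## 1. Introduction

The theory of steady water waves has moved far from small perturbations of a flat surface. In two dimensions there are rigorous constructions of waves with corners, of overhanging waves, and of waves that touch themselves. In three dimensions, the first global continuation theorem was obtained only recently by Hilder, To and Wahlén [HTW]. It concerns surfaces that are graphs, and its authors list the existence of overhanging three-dimensional waves as an open problem. Behind that problem lies a question with no counterpart in the plane. A surface in space that may overhang may also have handles, so which topologies do the steady equations admit? We show that every genus occurs, even for irrotational flow.

Let $\Lambda\subset\mathbb R^2$ be a lattice and $\mathbb T^2=\mathbb R^2/\Lambda$. The free surface is a closed embedded surface $\Gamma$ separating the two ends of $\mathbb T^2\times\mathbb R$. The fluid occupies the region $\Omega$ between $\Gamma$ and a flat bed. Its mean depth is $d=|\Omega|/|\mathbb T^2|$. We write $\mathbf n$ for the outward normal and $H=\operatorname{div}_\Gamma\mathbf n$, so that $H=2/R$ on a drop of radius $R$. The equations for the velocity $\mathbf u$ are

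$$
\begin{aligned}
\nabla\times\mathbf u=\alpha\mathbf u,\qquad \nabla\cdot\mathbf u&=0&&\text{in }\Omega,\\
\mathbf u\cdot\mathbf n&=0&&\text{on }\partial\Omega,\\
\tfrac12|\mathbf u|^2+gz+\sigma H&=Q&&\text{on }\Gamma .
\end{aligned}\tag{1.1}
$$

Here $g$ is gravity, $\sigma$ is the surface tension, $\alpha$ is the Beltrami constant and $Q$ is an unknown Bernoulli constant. Every solution solves the steady Euler equations with pressure $Q-\frac12|\mathbf u|^2-gz$. If $d=\infty$ there is no bed, and we require $\mathbf u-\mathbf U\in L^2(\Omega)$ for some laminar flow

$$\mathbf U=c_1(\cos\alpha z,-\sin\alpha z,0)+c_2(\sin\alpha z,\cos\alpha z,0).$$

### 1.1. Main results

A graph over $\mathbb T^2$ has genus one. Our first theorem provides all the other values.

**Theorem 1.1.** *Let $g\ge0$, $\sigma>0$, $\alpha\in\mathbb R$, $0<d\le\infty$ and $L>0$, and let $N\ge2$ be an integer. For every sufficiently small $\lambda>0$, problem (1.1) with $\Lambda=\lambda(2\pi\mathbb Z\times L\mathbb Z)$ has a smooth solution of mean depth $d$ whose free surface is connected, embedded and of genus $N$. The surface is invariant under no translations other than those in $\Lambda$.*

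The last assertion shows that the genus is not produced by repeating a smaller cell, and that the waves are genuinely three-dimensional. They necessarily overhang, so the theorem also settles the existence question in [HTW, Section 5].

The second theorem concerns self-contact, where a branch of waves is usually taken to end. Crapper's explicit waves $\Gamma_A$, $0\le A\le A^*$, lead from the flat surface to a wave $\Gamma_{A^*}$ that touches itself along a line.

**Theorem 1.2.** *Let $g=\alpha=0$, $\sigma=1$, $d=\infty$ and $\Lambda=2\pi\mathbb Z\times L\mathbb Z$, with $L$ outside a certain countable set. There is a set $\mathscr C$ of surfaces, connected in the Hausdorff metric, which contains $\Gamma_{A^*}$ and whose other elements are embedded free surfaces of genus two of smooth solutions to (1.1). For every small $\tau>0$, it contains a wave whose trough is spanned by one liquid bridge per cell, close to a catenoid of waist radius $\tau$.*

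The flat surface is therefore joined to waves of genus two by a connected set of solutions, with a change of topology at the touching wave. We now describe the proofs.

**Networks of drops.** Adding a uniform current along the crests of a Crapper wave leaves its shape unchanged but makes $Q$ as large as we wish. A ball of liquid at rest with radius $2\sigma/Q$ satisfies the same equations. We string such small drops along a network of segments anchored to the walls of the trough. Each neck between them pulls, so the network must be in equilibrium under tension. This is possible because the walls overhang.

**Non-resonance.** Every segment must hold a whole number of drops, which ties the amplitude $A$ to $Q$. We must avoid the many transverse resonances of the wave while respecting this relation. Close to the touching wave, $A$ depends only weakly on $Q$, and we show that resonances are then crossed transversally.

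**Gluing.** We replace each contact point by a catenoidal neck. The term $\frac12|\mathbf u|^2$ is nonlocal, and the fluid domain changes topology. We choose the flow with no net flux through any neck, and compare it by an energy estimate with the flow in the domain whose necks are capped off. This controls the nonlocal term without linearising it on the glued surface. Gravity, vorticity and the bed are added at the end, since they are small perturbations at short wavelengths.

### 1.2. Related results

Small doubly periodic waves were constructed in the irrotational case in [RS, CN, IP, BBM], and with vorticity in [LSW, SVW]. The global branches of [HTW] continue those of [LSW]. In all these works the surface is a graph. Overturned three-dimensional waves of genus one were computed numerically by Akers and Reeger [AR].

In two dimensions, Crapper's waves [Cr] persist under weak gravity [AAW, dB], as does the touching wave [CEG]. For constant vorticity, overhanging waves were obtained in [HW, DPMW], and a branch leading to self-contact was recently validated with computer assistance in [CH]. The closest of these works in method is that of Dávila, del Pino, Musso and Wheeler [DPMW], who join a disc to a strip by a thin neck. Their fluid domain is simply connected.

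Our geometric ideas come from the theory of constant mean curvature surfaces. Joining spheres by necks along a balanced graph is due to Kapouleas [Ka], and connected sums at a point of tangency were developed by Mazzeo, Pacard and Pollack [MPP]. Chains of small spheres along curves and networks appear in [BM, Bu], and the flux argument we use goes back to [KKS]. Lemma 2.1 is due to Okamoto and Shōji [OS], and we include a short proof by their method of recurrence relations. The convexity argument in Lemma 3.1 is familiar from the theory of cable frameworks [Co].

### 1.3. Outline

Section 2 studies the linearisation about Crapper's waves, and Section 3 constructs the networks. The gluing is carried out in Section 4, and the theorems are proved in Section 5. Section 6 lists some open questions. Appendix A constructs the velocity field in a given domain.

Until Section 5 we take $\sigma=1$, $g=\alpha=0$, $d=\infty$ and $\Lambda=2\pi\mathbb Z\times L\mathbb Z$. An object is called *symmetric* if it is invariant under $S(x,y,z)=(-x,-y,z)$. The *axis* is the line $x=y=0$.

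## 2. Crapper waves and their linearisation

### 2.1. Geometry

For $0<A<1$, Crapper's wave $\Gamma_A$ is independent of $y$. Its cross-section is the image of the real line under

$$x+iz=Z(\zeta)=\zeta-\frac{4iAe^{-i\zeta}}{1+Ae^{-i\zeta}},\qquad Z'=\Big(\frac{1-Ae^{-i\zeta}}{1+Ae^{-i\zeta}}\Big)^2,\qquad \operatorname{Im}\zeta\le0 .$$

For real $\zeta=\xi$, write $Z'=Je^{i\theta}$, $J=e^{-\varsigma}$ and $D_\pm=1+A^2\pm2A\cos\xi$. Then

$$x=\xi-\frac{4A\sin\xi}{D_+},\qquad J=\frac{D_-}{D_+},\qquad \theta=2\arctan\frac{2A\sin\xi}{1-A^2},\qquad H=-\frac{\theta'}{J}.$$

Let $c_1^2=(1-A^2)/(1+A^2)$, let $c_2\ge0$ be arbitrary, and put $\mathbf c=(c_1,c_2,0)$. One checks that $\theta'=c_1^2\sinh\varsigma$. This says that $\mathbf u=\nabla(c_1\operatorname{Re}\zeta+c_2y)$ solves (1.1) with $Q=\frac12|\mathbf c|^2$.

The bottom of the trough is at $\xi=0$. On $(0,\pi)$, the height $z$ increases and $x<\pi$. If $A>\sqrt2-1$, then $x$ has a nondegenerate local minimum $h(A)$ at the point $\xi_A\in(\pi/2,\pi)$ with $\sin\xi_A=(1-A^2)/2A$. At this point $H>0$, and

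$$h'(A)=-4(1-A^2)D_+^{-2}\sin\xi_A<0 .$$

Since $h(\sqrt2-1)=\pi/2-\sqrt2>0$ and $h(1/2)<0$, the function $h$ has a unique zero $A^*\in(\sqrt2-1,1/2)$. For $\sqrt2-1<A<A^*$ the wave is embedded, and its trough has an opening of width $2h(A)$. For $A\ge A^*$ we regard the fluid domain as immersed.

### 2.2. Nondegeneracy

Linearising $\frac12|\mathbf u|^2+H$ with respect to a normal displacement $v$, at fixed $\mathbf c$, gives the self-adjoint operator

$$\mathcal L_Av=-\Delta_\Gamma v+\big(\tfrac12\partial_{\mathbf n}|\mathbf u|^2-|\mathrm{II}|^2\big)v+\mathbf u\cdot\nabla\dot\varphi .$$

Here $\mathrm{II}$ is the second fundamental form, and $\dot\varphi$ is the decaying harmonic function with $\partial_{\mathbf n}\dot\varphi=\operatorname{div}_\Gamma(v\mathbf u)$. The last term is a pseudodifferential operator of order one. Vertical translation shows that $\mathcal L_An_3=0$. We call the wave *nondegenerate* if $n_3$ spans the symmetric part of the kernel.

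**Lemma 2.1.** *Every symmetric element of $\ker\mathcal L_A$ that is independent of $y$ is a multiple of $n_3$.*

*Proof.* Given such a $v$, let $W$ be the bounded periodic holomorphic function on the lower half-plane whose boundary values have imaginary part $v/J$ and odd real part. The maps $Z+\epsilon Z'W$ move the surface with normal velocity $v$, and the potential remains $c_1\operatorname{Re}\zeta+c_2y$.

Let $f=\sum f_ke^{ik\xi}$ be the variation of $\varsigma$. It is even, and $f_0=0$ because $(Z'W)'/Z'$ decays. The variation of $\theta'$ is $|\partial_\xi|f$, so the linearised equation is $|\partial_\xi|f=c_1^2f\cosh\varsigma$. Put $a=A^2$ and $b=c_1^2$. Since

$$\cosh\varsigma=\frac{1+4a+a^2+2a\cos2\xi}{1+a^2-2a\cos2\xi},$$

the equation becomes

$$a(|k+2|+b)f_{k+2}+a(|k-2|+b)f_{k-2}=\big[(1+a^2)|k|-b(1+4a+a^2)\big]f_k .$$

Taking $k=0$ gives $f_2=0$, so all $f_k$ with even index vanish.

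For odd $k$, the sequence $e_k=\operatorname{sgn}(k)\,a^{(|k|-1)/2}$ is a solution. The Wronskian $(k+b)(k+2+b)(f_{k+2}e_k-f_ke_{k+2})$ is constant for $k\ge1$ and tends to zero. Hence $f_k=f_1e_k$ for $k\ge1$. As $f_{-1}=f_1$ but $e_{-1}=-e_1$, the equation for $k=1$ gives $2a(1+b)f_1=0$. Thus $f=0$, and $Z'W$ is an imaginary constant. ∎

**Lemma 2.2.** *Let $A\in[2/5,1/2]$.*

*(a) For fixed $A$ and $c_2=0$, the wave is nondegenerate for all $L$ outside a countable set.*

*(b) For fixed $L$ there are $Q_0,\epsilon_0>0$ with the following property. If $Q\mapsto A(Q)\in[2/5,1/2]$ is smooth on an interval in $(Q_0,\infty)$ and $|QA'(Q)|\le\epsilon_0$, then the wave with parameters $(A(Q),Q)$ is nondegenerate for all but countably many $Q$.*

*Proof.* It remains to consider the modes $v=J^{-1}V(\xi)e^{i\mu y}$ with $\mu\in(2\pi/L)\mathbb Z\setminus\{0\}$. On these, $\mathcal L_A$ has the quadratic form

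$$\mathfrak q(V)=\int J^{-1}\Big(|(V/J)'|^2+(\mu^2+b_A)|V|^2\Big)d\xi-\|DV\|_*^2,\qquad DV=c_1(V/J^2)'+ic_2\mu V .$$

The function $b_A$ is smooth and independent of $c_2$, and

$$\|f\|_*^2=\sup_\varphi\Big(2\operatorname{Re}\int f\bar\varphi\,d\xi-\iint_{\operatorname{Im}\zeta<0}|\nabla\varphi|^2+\mu^2|Z'|^2|\varphi|^2\Big).$$

The form $\mathfrak q$ is a compact perturbation of a coercive form on $H^1$.

Suppose that $\mathfrak q_t$ is a $C^1$ family of such forms, with normalised kernel elements $V_n$ at parameters $t_n\to t$, $t_n\neq t$. A subsequence converges to a kernel element $V\ne0$. The identity $(\mathfrak q_{t_n}-\mathfrak q_t)(V_n,V)=0$ then gives $\partial_t\mathfrak q(V)=0$. So there are only countably many singular parameters whenever $\partial_t\mathfrak q$ is definite on the kernel. This proves (a), because $\partial_\mu\mathfrak q>0$ for $\mu>0$ and $c_2=0$.

For (b), put $\|V\|_s^2=\sum_k(k^2+\mu^2)^s|V_k|^2$. Then $\|\cdot\|_*\simeq\|\cdot\|_{-1/2}$. All constants in the following are independent of $A$, $\mu$ and $c_2$.

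Let $V\neq0$ be in the kernel and set $E=\|DV\|_*^2$. From $\mathfrak q(V)=0$ we get

$$E\lesssim\|V\|_1^2\lesssim E+\|V\|_0^2 .$$

Since $|\mu|\ge2\pi/L$, it follows that $c_2\|V\|_{-1/2}\lesssim E^{1/2}+\|V\|_{1/2}\lesssim\|V\|_1$. Interpolation gives $\|V\|_{1/2}\lesssim c_2^{-1/3}\|V\|_1$. For large $c_2$ we therefore have $E\simeq\|V\|_1^2$ and

$$c_2\partial_{c_2}\mathfrak q(V)=-2E+O(E^{1/2}\|V\|_{1/2})\le-E .$$

At fixed $c_2$ we have $|\partial_A\mathfrak q(V)|\lesssim E$. Indeed, $\|\partial_ADV\|_*\lesssim\|V\|_{1/2}$, and $|\partial_A\|f\|_*^2|\lesssim\|f\|_*^2$ for fixed $f$.

Finally, $c_2^2=2Q-c_1^2$ gives $(Q/c_2)\,dc_2/dQ\ge1/4$ for large $Q$. Hence

$$Q\frac{d\mathfrak q}{dQ}(V)\le-\frac E4+C\epsilon_0E<0$$

if $\epsilon_0$ is small. There are countably many values of $\mu$, so (b) follows. ∎

## 3. Networks of drops

Let $\sqrt2-1<A<A^*$. Consider a finite symmetric graph, embedded in $\mathbb T^2\times\mathbb R$ with straight edges. Its vertices of degree one are called *anchors* and the others *junctions*. We assume that the anchors lie on $\Gamma_A$ and that the rest of the graph lies in the air. Let $\nu_{e,i}$ be the unit vector pointing from the junction $i$ along the edge $e$. We call the graph a *web* if the following conditions hold.

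- **(W1)** The graph is connected, and edges at a common junction form angles greater than $\pi/3$. The edge at each anchor meets $\Gamma_A$ orthogonally. Each anchor either lies where $H>0$ or is the point where the axis meets the bottom of the trough. There is at least one anchor of the first kind.
- **(W2)** There are symmetric tensions $\omega_e>0$ with $\sum_{e\ni i}\omega_e\nu_{e,i}=0$ at every junction.
- **(W3)** Every symmetric real solution of the equations in (W2) is a multiple of $\omega$.

We normalise $\sum\omega_e=1$. Let $X$ denote the positions of the junctions, which we vary only symmetrically. Let $\ell_e(X,A)$ be the length of $e$, where anchors slide along $\Gamma_A$ so that their edges stay orthogonal to it. Then (W2) says that $\nabla_X\sum\omega_e\ell_e=0$. We define

$$\varkappa=\frac{\sum\omega_e\ell_e}{|\sum\omega_e\partial_A\ell_e|}\in(0,\infty].$$

**Lemma 3.1.** *For any web, the following hold.*

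*(a) Each $D_X^2\ell_e$ is nonnegative. If $D_X\ell_e\dot X=0$ and $D_X^2\ell_e(\dot X,\dot X)=0$ for all $e$, then $\dot X=0$.*

*(b) If $\varkappa<\infty$, then $(X,A,\omega)\mapsto\big((\ell_e)_e,\nabla_X\sum\omega_e\ell_e\big)$ is a local diffeomorphism on symmetric data with $\sum\omega_e=1$.*

*Proof.* (a) For an edge between junctions, $\ell_e$ is convex, and the two conditions force both ends to have the same displacement. For an anchor with $H>0$, $\ell_e$ is the distance to a strictly convex cylinder. It is convex, and the conditions force the displacement to be parallel to the $y$-direction. For the anchor on the axis, $\ell_e$ is affine, since the adjacent junction can only move vertically.

By connectedness, $\dot X$ is a translation. It is vertical by symmetry and parallel to the $y$-direction because of the anchors. Hence it vanishes.

(b) The dimensions agree, so let $(\dot X,\dot A,\dot\omega)$ lie in the kernel of the differential. Pairing the first component with $\omega$ gives $\dot A=0$, and hence $D_X\ell_e\dot X=0$ for all $e$. Pairing the second component with $\dot X$ gives $\sum\omega_eD_X^2\ell_e(\dot X,\dot X)=0$, so $\dot X=0$ by (a). Then $\dot\omega=0$ by (W3) and the normalisation. ∎

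**Lemma 3.2.** *For all $N\ge2$ and $\epsilon>0$ there is a web with $\varkappa<\epsilon$ whose numbers $E$ of edges and $n$ of junctions satisfy $1+E-n=N$.*

*Proof.* We first explain how to add edges to a web with lengths $\ell_e^0$. Subdividing edges symmetrically by junctions of degree two preserves (W1)–(W3) and $\varkappa$. Suppose that we then add a symmetric set of segments so that the graph is still embedded and satisfies (W1). Consider

$$\sum_{e\text{ old}}\frac{\omega_e}{2\ell_e^0}\,\ell_e^2+\frac\delta2\sum_{e\text{ new}}\ell_e^2 .$$

For $\delta=0$ the old web is a critical point, and it is nondegenerate by Lemma 3.1(a). For small $\delta>0$ we obtain a nearby critical point. It satisfies (W1), and (W2) with tensions proportional to $\omega_e\ell_e/\ell_e^0$ and $\delta\ell_e$. The value of $\varkappa$ changes arbitrarily little. Only (W3) has to be checked.

For $N=2$, take the horizontal segment in the plane $y=0$ across the opening of the trough, with a junction at its midpoint. This is a web with $\varkappa=h(A)/|h'(A)|$, which is less than $\epsilon$ for $A$ close to $A^*$.

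For $N=3$, add the vertical segment from that junction to the bottom of the trough. The junction moves slightly down, so the two edges $B^\pm$ leading to the walls are now slanted. The vertical balance at the junction gives (W3).

For $N>3$, choose $N-3$ distinct points $(x_k,0,z_k)$ of $B^+$ close to the junction. Their heights are distinct. Add the horizontal segments from $(x_k,0,z_k)$ to $(-x_k,L,z_k)$. These are symmetric, disjoint, contained in the air and almost orthogonal to $B^\pm$. Each adds two junctions and three edges.

After the perturbation, every new junction has three edges, no two of them parallel. So if one of its three tensions vanishes, all three do. A symmetric solution of the balance equations that vanishes on the anchor edge of $B^+$ therefore vanishes identically, which gives (W3). ∎

A *necklace of radius $R$* is a web with the following properties.

- Edges between junctions have length $2R$, and anchor edges have length $R$.
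- The closed balls of radius $R$ about the junctions meet each other and $\Gamma_A$ only at the points of tangency prescribed by the edges.
- $R|H|<1$ on $\Gamma_A$.

**Proposition 3.3.** *Let a web satisfy $\varkappa<\epsilon_0$, with $\epsilon_0$ from Lemma 2.2. Then an arbitrarily close web, with a nearby value of $A$, can be subdivided into a necklace of arbitrarily small radius $R$ such that $\varkappa<\infty$ and the wave with $Q=2/R$ is nondegenerate.*

*Proof.* For small $R_0$, choose symmetric integers $m_e$ with $|R_0m_e-\ell_e|\le R_0$. We take $m_e$ odd for anchor edges and even otherwise. For $R$ near $R_0$, Lemma 3.1(b) gives a nearby web with $\ell_e=Rm_e$ and $A=A(R)$. Here we use that (W1) and (W3) persist under small changes.

Differentiating $\ell_e=Rm_e$ and pairing with $\omega$ yields $|RA'(R)|=\varkappa<\epsilon_0$. By Lemma 2.2(b), we may choose $R$ such that the wave with $Q=2/R$ is nondegenerate.

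Now subdivide the edges at intervals of $2R$. Two centres on different edges at distances $2Ra$ and $2Rb$ from a common junction, with $a,b\ge1$, have squared distance greater than $4R^2(a^2+b^2-ab)\ge4R^2$ by (W1). All other unwanted contacts are excluded when $R$ is small. ∎

Subdivision does not change $1+E-n$.

## 4. Gluing

We treat two limiting configurations together.

- **(I)** A necklace of radius $R$ with $\varkappa<\infty$, in the trough of a nondegenerate wave with $Q=2/R$ and $c_2>0$. Each junction is the centre of a drop, and each edge $e$ gives one contact. When $A$ varies, we adjust $c_2$ to keep $Q$ fixed.
- **(II)** The wave $\Gamma_{A^*}$ with $c_2=0$, assumed nondegenerate. There are no drops and only one contact, at the point where the axis meets the line of self-contact. When $A$ varies, we keep $c_2=0$.

**Theorem 4.1.** *In either case, for every small $\tau>0$ there is a smooth symmetric solution of (1.1) whose surface is embedded and is obtained from a small perturbation of the configuration by replacing each contact with a neck. The neck at $e$ is asymptotic to a catenoid of waist radius $\tau\omega_e$ as $\tau\to0$, where $\omega_e=1$ in case (II).*

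Implicit constants in this section depend only on the configuration, and $\gamma=1/20$. All parameters and unknowns are symmetric, and all auxiliary choices are made equivariantly. Note that $S$ may exchange the two sides of a contact.

### 4.1. Parameters

Let $\Sigma$ be the disjoint union of the wave $\Sigma_0$ and the spheres $\Sigma_1,\dots,\Sigma_n$. A parameter $p$ consists of

- the amplitude $A$ and the centres $X$ of the drops;
- weights $\omega_e>0$ with sum one;
- for each contact, a point $a_e$ and a direction $\nu_e$.

The given configuration, with its contact points and common normals, defines the value $p_0$. We consider only $p$ close to $p_0$.

At each contact we use Euclidean coordinates $(\mathsf x,t)\in\mathbb R^2\times\mathbb R$ with origin $a_e$ and $t$-axis $\nu_e$. They are obtained from those at $p_0$ by a translation and the shortest rotation. Write $r=|\mathsf x|$. For $r\le4r_0$, with $r_0$ small and fixed, the two sheets $j=(e,\pm)$ are graphs $\pm t=f_j(\mathsf x)$, and the fluid lies in $\pm t>f_j$. Put

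$$Y_i(p)=\sum_{e\ni i}\omega_e\nu_{e,i},\qquad \Theta(p)=\big((f_j(0),\nabla f_j(0))_j,\ (Y_i(p))_i\big),$$

where $\nu_{e,i}=\pm\nu_e$ points out of the drop $i$. Then $\Theta(p_0)=0$.

**Lemma 4.2.** *The map $\Theta$ is a local diffeomorphism at $p_0$ between the spaces of symmetric data.*

*Proof.* In case (I), the Hessian of $f_{e,+}+f_{e,-}$ is positive definite. For given $(A,X)$, the equations $f_{e,+}(0)=f_{e,-}(0)$ and $\nabla f_{e,\pm}(0)=0$ therefore determine $(a_e,\nu_e)$ nondegenerately. They place $a_e$ at the midpoint of the common normal of the two bodies. For this choice, $f_{e,+}(0)+f_{e,-}(0)$ differs from $\ell_e$ by a constant, and $Y=-\nabla_X\sum\omega_e\ell_e$. Now apply Lemma 3.1(b).

In case (II), symmetry forces $a_e=(0,0,z_e)$ and $\nu_e=(\cos\vartheta,\sin\vartheta,0)$, and one sheet determines the other. Write that sheet as $x=F_A(z)$. Up to signs,

$$\Theta=\big(F_A(z_e)/\cos\vartheta,\ F_A'(z_e)/\cos\vartheta,\ \tan\vartheta\big).$$

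The Jacobian with respect to $(A,z_e,\vartheta)$ is nonzero, because $F_A'=0$, $F_A''>0$ and $h'\ne0$ at $p_0$. ∎

We identify the configurations for different $p$ with $\Sigma$, smoothly in $p$ and preserving the coordinate $\mathsf x$ on each disc $r\le4r_0$. We extend $r$ to $\Sigma$ so that $r\ge4r_0$ outside these discs. Choose a unit field $\mathbf v$, smooth in $p$, which points out of the fluid and equals $\mp\partial_t$ on the disc $(e,\pm)$.

For a function $w$ on $\Sigma$, displace the configuration by $w\mathbf v$. On the discs, this gives the graphs $\pm t=f_j-w$. Let $\mathcal H(p,w)$ and $\mathcal B(p,w)$ be the values of $H$ and $\frac12|\mathbf u|^2$ on the displaced surface, where $\mathbf u$ is the flow (A.1). This flow vanishes in the drops, and $\mathcal H(p,0)+\mathcal B(p,0)=Q(p)$.

To study $\mathcal B$, extend $w$ constantly along the normals of $\Sigma_0$ and cut it off. This extension lets us pull the potential back to the fixed domain below $\Sigma_0$, where it satisfies

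$$\nabla\cdot(\mathcal A\nabla\varphi)=0,\qquad \mathcal A\nabla\varphi\cdot\mathbf n=0 .\tag{4.1}$$

The matrix $\mathcal A$ is a smooth function of $p$, the extension and its gradient, and it is the identity at large depth. By energy and Schauder estimates, $\mathcal B$ is a smooth map from a neighbourhood of $(p_0,0)$, with $w\in C^{1,\gamma}$, into $C^{0,\gamma}$.

### 4.2. Linear theory

Let $\mathcal H'$ and $\mathcal B'$ be the derivatives with respect to $w$ at $(p_0,0)$, and put $\mathcal L=\mathcal H'+\mathcal B'$. Acting on the normal component $(\mathbf v\cdot\mathbf n)w$, the operator $\mathcal L$ equals $\mathcal L_A$ on the wave and $-\Delta-2/R^2$ on the spheres.

The wave is nondegenerate and $\int_{\Sigma_0}n_3\ne0$. Hence, for symmetric $T$ with $\int_{\Sigma_i}T\mathbf n=0$ for all $i\ge1$, there is a solution $(\psi,\beta)$, linear in $T$, of

$$\mathcal L\psi-\beta=T,\qquad \|\psi\|_{W^{2,s}}+|\beta|\lesssim_s\|T\|_{L^s}\quad(1<s<\infty).\tag{4.2}$$

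The number $\beta$ will be a correction to the Bernoulli constant.

Next let $\mathcal C=\{r=\cosh t\}$ be the catenoid, with the fluid in $r<\cosh t$. Choose a unit field $\mathbf v$ pointing out of the fluid which is invariant under the isometries of $\mathcal C$ and equals $\mp\partial_t$ on the ends $\{r\ge2,\ \pm t>0\}$. Let $\mathcal J$ be the linearised mean curvature for displacements along $\mathbf v$, and write

$$\langle\phi\rangle=|\nabla^2\phi|+r^{-1}|\nabla\phi|+r^{-2}|\phi| .$$

On the ends, in the coordinate $\mathsf x$, we have $\mathcal J\phi=-\Delta\phi+O(r^{-2})\langle\phi\rangle$.

**Lemma 4.3.** *The operator $\mathcal J$ has a right inverse $G$ which commutes with the isometries of $\mathcal C$ and satisfies $\|\langle GT\rangle\|_{L^4}\lesssim\|T\|_{L^4}$.*

*Proof.* In the conformal coordinates $(t,\theta)$, and acting on the normal component, $-\cosh^2t\,\mathcal J$ becomes

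$$P=\partial_t^2+\partial_\theta^2+2\operatorname{sech}^2t .$$

Our norms are those of $W^{2,4}$ and $L^4$ on the cylinder, with growth $e^{\delta|t|}$ allowed and $\delta=3/2$. For $\delta\notin\mathbb Z$, the operator $P$ is Fredholm between these spaces, and its cokernel is the kernel in the dual space with weight $-\delta$ [LM].

This kernel is trivial. Fourier modes $|m|\ge2$ are excluded because $m^2>2\operatorname{sech}^2t$. For $|m|\le1$, no nonzero solution of the ordinary differential equation decays faster than $e^{-|t|}$. So $P$ is onto, and we average a right inverse over the compact isometry group. ∎

### 4.3. The glued surface

Fix a cutoff $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and write $\chi_s=\chi(r/s)$. Set

$$\rho=\tau^{2/3},\qquad\rho_*=\tau^{19/20}.$$

The unknown is $U=(T_0,(T_e)_e,Y)$, with $T_0\in L^4(\Sigma)$, $T_e\in L^4(\mathcal C)$ and $Y\in(\mathbb R^3)^n$. Let $\mathcal K_\tau$ be the convex set of symmetric $U$ such that $T_0=0$ for $r<\rho/2$, $\int_{\Sigma_i}T_0\mathbf n=0$ for all $i\ge1$, and

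$$\|T_0\|_{L^4}\le\tau^{1/4},\quad \|T_0\|_{L^{5/4}}\le\tau|\log\tau|^{3/4},\quad \tau^{1/2}\|T_e\|_{L^4(\mathcal C)}\le\tau^{3/10},\quad |Y|\le\tau^{3/4}.\tag{4.3}$$

We associate a surface $\Gamma(U)$ with each $U\in\mathcal K_\tau$.

First solve (4.2) with $T=T_0$. Interpolation gives $\|T_0\|_{L^{20/9}}\lesssim\tau^{23/44}|\log\tau|$. Since $W^{2,20/9}\subset C^{1,1/10}$, we obtain

$$\|\psi\|_{W^{2,4}}\lesssim\tau^{1/4},\qquad \|\psi\|_{W^{2,5/4}}+\|\psi\|_\infty+|\beta|\lesssim\tau|\log\tau|^{3/4},\qquad \|\psi\|_{C^{1,\gamma}}\lesssim\tau^{0.52}.\tag{4.4}$$

Next put $\tau_e=\tau\omega_e$ and $k_j=f_j-\psi-\tau_e\log(2/\tau_e)$. By Lemma 4.2, the equations

$$k_j(0)=0,\qquad\nabla k_j(0)=0,\qquad Y(p)=Y\tag{4.5}$$

determine $p$, and $|p-p_0|\lesssim\tau^{0.52}$.

Transfer $T_e$ to $\mathcal C_e=\tau_e\mathcal C$ by dilation, and let $\phi_e$ be $\tau_e^2$ times the dilation of $GT_e$. Then $\mathcal J_e\phi_e=T_e$, where $\mathcal J_e$ is the linearised mean curvature on $\mathcal C_e$. By scaling and Morrey's inequality,

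$$\|\langle\phi_e\rangle\|_{L^4(\mathcal C_e)}\lesssim\tau^{3/10},\qquad r^{-1}|\phi_e|+|\nabla\phi_e|\lesssim\tau^{3/10}r^{1/2}.\tag{4.6}$$

The same bound holds for the scale-invariant Hölder seminorm of $\nabla\phi_e$. Moreover, (4.5) and Hardy's inequality give, for $s\le2\rho$,

$$\|\langle k_j\rangle\|_{L^4(r\le s)}\lesssim\|\nabla^2k_j\|_{L^4(r\le s)}\lesssim\tau^{1/4}.\tag{4.7}$$

The *inner piece* at $e$ is the part $r\le\rho$ of $\mathcal C_e$, displaced by $v\mathbf v$, where

$$v=\phi_e-\eta k_j,\qquad\eta=1-\chi_{2\tau_e}.$$

The *outer piece* is the part $r\ge4\tau_e$ of $\Sigma$, displaced by $w\mathbf v$. Here $w=\psi$ outside the discs, and on the discs

$$w=\psi-\tau_e\chi_{r_0}\log r+\chi_\rho\varpi,\qquad \varpi=\phi_e+\tau_e\log(2r/\tau_e)-\tau_e\operatorname{arccosh}(r/\tau_e).$$

For $4\tau_e\le r\le\rho$, both pieces are the graphs $\pm t=\tau_e\operatorname{arccosh}(r/\tau_e)+k_j-\phi_e$. Their union is the closed surface $\Gamma=\Gamma(U)$.

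**Lemma 4.4.** *For small $\tau$, the surface $\Gamma(U)$ is embedded.*

*Proof.* For $r\le2\rho$, the surface is a $C^1$-small perturbation of $\mathcal C_e$. By (4.6) and (4.7), its displacement is $O(\tau^{1/4}\rho^{3/2})=o(\tau)$. So this part is embedded.

By (4.4) and (4.5), $f_j(0)=\tau_e|\log\tau|+O(\tau|\log\tau|^{3/4})$ and $|\nabla f_j(0)|^2=o(\tau)$. The gap between the two undisplaced sheets is therefore at least $(2-o(1))\tau_e|\log\tau|$. In case (I) this follows from the uniform convexity of $f_{e,+}+f_{e,-}$. In case (II) it holds along the whole line of near-contact, because $h(A)=f_j(0)+O(|\nabla f_j(0)|^2)$.

For $r\ge\rho$, each of the two sheets is displaced by at most $(\frac23+o(1))\tau_e|\log\tau|$, so they remain disjoint. All other pairs of sheets are a fixed distance apart. ∎

### 4.4. Estimates for the velocity

Let $\mathbf u$ be the flow (A.1) in the region $\Omega$ below $\Gamma(U)$, with $\mathbf c=\mathbf c(p)$.

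**Lemma 4.5.** *On $\Gamma$ we have $|\mathbf u|\lesssim1+(\rho_*/r)^{3/2}$. On the drops, up to the waists of their necks, we have $|\mathbf u|\lesssim(\rho_*/r)^{3/2}$. For $r\ge\rho/2$,*

$$\big|\tfrac12|\mathbf u|^2-\mathcal B(p,\psi)\big|\lesssim\tau|\log\tau|^{1/2}r^{-3/2}.\tag{4.8}$$

*Proof.* *Step 1: capping the necks.* Define $w^\flat=\psi+w_1$, where on each disc

$$w_1=(1-\chi_{\rho_*})(w-\psi)+\chi_{\rho_*}\tau_e|\log\rho_*| ,$$

and $w_1=0$ elsewhere. Then $w^\flat=w$ for $r\ge2\rho_*$. By (4.6), $\nabla w_1$ and its scale-invariant $\gamma$-Hölder seminorm are $O(\tau/(r+\rho_*))$. Consequently

$$\|w_1\|_{C^{1,\gamma}}\lesssim\tau\rho_*^{-1-\gamma}=o(1),\qquad\|w_1\|_{H^1}\lesssim\tau|\log\tau|^{1/2}.$$

Let $\Omega^\flat$ and $\mathbf u^\flat$ be the domain and flow belonging to $(p,w^\flat)$. Then $\mathbf u^\flat$ is uniformly bounded and vanishes in the drops. The domains $\Omega$ and $\Omega^\flat$ agree outside the balls of radius $3\rho_*$ about the points $a_e$. Between the radii $3\rho_*$ and $6\rho_*$, the fluid occupies two regions that are $C^1$-close to hemispherical shells.

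*Step 2: an energy estimate.* Given a curl-free field on either domain, write it as $\nabla\varphi$ in each such shell, with $\varphi$ of mean zero. Replace it there by $\nabla(\kappa\varphi)$, where $\kappa$ is a radial cutoff increasing from $0$ to $1$, and replace it by zero inside the smaller ball. The result is curl-free on both domains. By Poincaré's inequality, this operation is uniformly bounded in $L^2$ of the shell.

Applying it to $\mathbf u^\flat$ gives a field $\tilde{\mathbf u}$ with $\mathbf e=\mathbf u-\tilde{\mathbf u}\in\mathcal G(\Omega)$, in the notation of Appendix A. Applying it to $\mathbf e$ gives $\mathbf e^\flat\in\mathcal G(\Omega^\flat)$. By the orthogonality in (A.1) on both domains,

$$\|\mathbf e\|_{L^2}^2=\int_{\Omega^\flat}(\mathbf u^\flat-\vartheta\mathbf c)\cdot\mathbf e^\flat-\int_\Omega(\tilde{\mathbf u}-\vartheta\mathbf c)\cdot\mathbf e\lesssim\rho_*^{3/2}\|\mathbf e\|_{L^2},$$

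since the integrands agree outside the balls of radius $6\rho_*$. Thus $\|\mathbf e\|_{L^2}\lesssim\rho_*^{3/2}$.

At each point of $\Gamma$, take a ball whose radius is a small multiple of $r$, and consider the component of the fluid in this ball adjacent to the point. After rescaling, its boundary is uniformly $C^{1,\gamma}$. The local estimate for the Neumann problem gives

$$|\mathbf u|\lesssim(\rho_*/r)^{3/2}\quad(r\le10\rho_*),\qquad|\mathbf u-\mathbf u^\flat|\lesssim(\rho_*/r)^{3/2}\quad(r\ge10\rho_*).$$

This proves the first two claims.

*Step 3: removing $w_1$.* Let $(\mathcal A^\flat,\varphi^\flat)$ and $(\mathcal A,\varphi)$ be the coefficients and potentials in (4.1) for $w^\flat$ and $\psi$. Then

$$\nabla\cdot\big(\mathcal A^\flat\nabla(\varphi^\flat-\varphi)\big)=\nabla\cdot\big((\mathcal A-\mathcal A^\flat)\nabla\varphi\big),$$

with the corresponding conormal condition. The energy estimate gives $\|\nabla(\varphi^\flat-\varphi)\|_{L^2}\lesssim\|w_1\|_{H^1}$.

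On the balls used above, $\mathcal A-\mathcal A^\flat$ is $O(\tau/r)$ in the rescaled $C^{0,\gamma}$ norm. The local Schauder estimate therefore yields

$$|\mathcal B(p,w^\flat)-\mathcal B(p,\psi)|\lesssim\tau|\log\tau|^{1/2}r^{-3/2}\qquad(r\ge\rho/2).$$

Together with Step 2 and $\rho_*^{3/2}\le\tau$, this proves (4.8). ∎

### 4.5. The fixed point problem

On $\Gamma(U)$ define

$$\mathcal E=H+\tfrac12|\mathbf u|^2-Q(p)-\beta,\qquad\mathcal T=T_0+\sum_e\chi_\rho T_e-\mathcal E .$$

Let $\Gamma_i$ be the part of $\Gamma$ that belongs to the drop $i$ and is bounded by the waists of its necks.

**Proposition 4.6.** *Uniformly for $U\in\mathcal K_\tau$,*

$$\|\mathcal T\|_{L^4(r\ge\rho/2)}\lesssim\tau^{3/10},\qquad\|\mathcal T\|_{L^{5/4}(r\ge\rho/2)}\lesssim\tau|\log\tau|^{1/2},\tag{4.9}$$

$$\|\mathcal T\|_{L^4(r\le\rho)}\lesssim\tau^{1/3},\tag{4.10}$$

$$\int_{\Gamma_i}\mathcal E\,\mathbf n\,dS=-2\pi\tau Y_i+O(\tau^{9/5}).\tag{4.11}$$

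*Proof.* *The outer region.* For $r\ge\rho/2$, equation (4.2) shows that $-\mathcal T$ is the sum of the five terms in the table. The last two columns bound their norms up to constants.

| Term | $L^4$ | $L^{5/4}$ |
|---|---|---|
| $\mathcal H(p,w)-\mathcal H(p,0)-\mathcal H'w$ | $\tau^{1/3}$ | $\tau^{16/15}$ |
| $-\mathcal H'(\tau_e\chi_{r_0}\log r)$ | $\tau$ | $\tau$ |
| $\mathcal H'(\chi_\rho\varpi)-\chi_\rho T_e$ | $\tau^{3/10}$ | $\tau^{31/30}$ |
| $\frac12\lvert\mathbf u\rvert^2-\mathcal B(p,\psi)$ | $\tau^{1/3}\lvert\log\tau\rvert^{1/2}$ | $\tau\lvert\log\tau\rvert^{1/2}$ |
| $\mathcal B(p,\psi)-\mathcal B(p,0)-\mathcal B'\psi$ | $\tau^{1.04}$ | $\tau^{1.04}$ |

The first term is bounded pointwise by a multiple of

$$(|p-p_0|+|w|+|\nabla w|)(|w|+|\nabla w|+|\nabla^2w|).$$

The first factor is $O(\tau/\rho)=O(\tau^{1/3})$. The second has norm $O(\tau\rho^{-3/2})=O(1)$ in $L^4$, and $O(\tau\rho^{-2/5})$ in $L^{5/4}$.

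For the second term, note that $\nabla f_j(0)=0$ at $p_0$. On the discs we therefore have

$$\mathcal H'=-\Delta+O(r^2)\nabla^2+O(r)\nabla ,\tag{4.12}$$

so this term is $O(\tau)$ pointwise.

For the third term we use (4.6) and $\langle\varpi-\phi_e\rangle\lesssim\tau^3r^{-4}$. It is supported in $r\le2\rho$, so Hölder's inequality gains the factor $\rho^{11/10}$ in $L^{5/4}$.

The fourth line follows from (4.8). The fifth follows from (4.4) and the smoothness of $\mathcal B$. This proves (4.9).

*The inner region.* For $r\le\rho$ we have $H=\mathcal J_ev+\mathcal R$, with $|\mathcal R|\lesssim(|v|/r+|\nabla v|)\langle v\rangle$. Hence

$$\mathcal T=T_0+\mathcal J_e(\eta k_j)-\mathcal R-\big(\tfrac12|\mathbf u|^2-Q-\beta\big).$$

By (4.6) and (4.7), $\|\mathcal R\|_{L^4}\lesssim\tau^{1/2}\rho^{1/2}$. By Lemma 4.5, the last bracket has $L^4$ norm at most a multiple of

$$\rho^{1/2}+\rho_*^3\tau^{-5/2}\lesssim\tau^{1/3}.$$

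Since $\eta=1$ on the support of $T_0$,

$$T_0+\mathcal J_e(\eta k_j)=\eta(T_0-\Delta k_j)+O(\tau^2r^{-2})\langle k_j\rangle .$$

Now $T_0=\mathcal H'\psi+\mathcal B'\psi-\beta$, and $\mathcal B'\psi$, $\beta$ and $\Delta f_j$ are bounded. With (4.12), this gives

$$\|T_0-\Delta k_j\|_{L^4(r\le\rho)}\lesssim\rho^{1/2}=\tau^{1/3}.$$

It remains to bound the term containing $\langle k_j\rangle$. On $r\le\rho/2$ we have $T_0=0$, so $\|\Delta k_j\|_{L^4}\lesssim\rho^{1/2}$ there. Split $k_j$ on this disc into a harmonic function and a function with zero boundary values. The Calderón–Zygmund estimate, the interior estimate for harmonic functions and (4.7) give

$$\|\langle k_j\rangle\|_{L^4(r\le s)}\lesssim\rho^{1/2}+(s/\rho)^{1/2}\tau^{1/4}\qquad(s\le\rho).$$

Summing over dyadic $s$ between $\tau_e$ and $\rho$, we obtain

$$\|\tau^2r^{-2}\langle k_j\rangle\|_{L^4(\tau_e\le r\le\rho)}\lesssim\rho^{1/2}+(\tau/\rho)^{1/2}\tau^{1/4}\lesssim\tau^{1/3}.$$

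This proves (4.10).

*The forces.* The first variation formula gives $\int_{\Gamma_i}H\mathbf n=-\oint_{\partial\Gamma_i}\boldsymbol\mu$, where $\boldsymbol\mu$ is the outward conormal. Near each waist we have $v=\phi_e$, and $|v|/\tau+|\nabla v|\lesssim\tau^{4/5}$ by (4.6). The waist at $e$ therefore contributes $-2\pi\tau_e\nu_{e,i}+O(\tau^{9/5})$.

Moreover, $\int_{\Gamma_i}\mathbf n=O(\tau^2)$ by Stokes' theorem, and $\int_{\Gamma_i}|\mathbf u|^2\lesssim\rho_*^3/\tau=\tau^{1.85}$ by Lemma 4.5. Now (4.11) follows from (4.5). ∎

*Proof of Theorem 4.1.* On each sphere $\Sigma_i$, let $\mathbf Z_i$ be $\mathbf n$ times a fixed nonzero, nonnegative cutoff that vanishes on the discs. For a function $T$ on $\Sigma$, define

$$\Pi T=T-\sum_i\mathbf b_i\cdot\mathbf Z_i,$$

with $\mathbf b_i\in\mathbb R^3$ chosen so that $\int_{\Sigma_i}(\Pi T)\mathbf n=0$. Then $|\mathbf b_i|\lesssim\|T\|_{L^1}$. Define a map $\mathcal N_\tau$ on $\mathcal K_\tau$ by

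$$T_0\mapsto\Pi\big((1-\chi_{\rho/2})\mathcal T\big),\qquad T_e\mapsto\chi_{\rho/2}\mathcal T,\qquad Y_i\mapsto Y_i+\frac1{2\pi\tau}\int_{\Gamma_i}\mathcal E\,\mathbf n\,dS .$$

By Proposition 4.6, $\mathcal N_\tau U$ satisfies each inequality in (4.3) with an additional factor $o(1)$. So $\mathcal N_\tau$ maps $\mathcal K_\tau$ into itself for small $\tau$.

The set $\mathcal K_\tau$ is convex, and it is compact and metrisable in the weak topology. If $U_k\rightharpoonup U$, then the parameters converge, and the surfaces converge in $C^{1,\gamma}$ and weakly in $W^{2,4}$. The velocities on the surfaces converge uniformly. The mean curvatures converge weakly, because they are affine in the second derivatives. Hence $\mathcal N_\tau$ is weakly continuous, and it has a fixed point by the Schauder–Tychonoff theorem.

At a fixed point we have $T_0+\sum\chi_\rho T_e=\mathcal T-\sum\mathbf b_i\cdot\mathbf Z_i$. This means that $\mathcal E=-\sum\mathbf b_i\cdot\mathbf Z_i$. We also have $\int_{\Gamma_i}\mathcal E\mathbf n=0$. The matrices $\int_{\Gamma_i}\mathbf n\otimes\mathbf Z_i$ are close to fixed positive definite matrices, so every $\mathbf b_i$ vanishes.

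Thus $\mathcal E=0$, which is the dynamic boundary condition with Bernoulli constant $Q(p)+\beta$. Since $\mathbf u\in C^{0,\gamma}$, we obtain $\Gamma\in C^{2,\gamma}$. Alternating Schauder estimates for the flow and for the mean curvature equation gives smoothness. ∎

## 5. Proofs of the main theorems

*Proof of Theorem 1.1.* Measure lengths in units of $\lambda$ and velocities in units of $(\sigma/\lambda)^{1/2}$. The surface tension becomes $1$, and $(g,\alpha,d)$ becomes

$$(g\lambda^2/\sigma,\ \alpha\lambda,\ d/\lambda).$$

It therefore suffices to treat all sufficiently small $g$, $|\alpha|$ and $1/d$.

Lemma 3.2 and Proposition 3.3 provide a configuration of type (I) with $1+E-n=N$. The surfaces $\Gamma(U)$ consist of a torus and $n$ spheres joined by $E$ necks. They are connected and have Euler characteristic $2n-2E$, so their genus is $N$.

Fix a small $\tau$. The surfaces $\Gamma(U)$, $U\in\mathcal K_\tau$, form a compact family in $C^{1,\gamma}$. Below each of them, place the bed so that the mean depth is $d$, and let $\hat{\mathbf u}$ be the Beltrami flow of Lemma A.1. In the definition of $\mathcal N_\tau$, replace $\mathcal E$ by

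$$\mathcal E+gz+\tfrac12\big(|\hat{\mathbf u}|^2-|\mathbf u|^2\big).$$

The added term is symmetric and depends continuously on $U$. It tends to zero uniformly as $(g,\alpha,1/d)\to0$. Since $\mathcal N_\tau U$ satisfies (4.3) with room to spare, the modified map still takes $\mathcal K_\tau$ into itself. As before, its fixed point is a smooth solution, now of the full problem (1.1).

It remains to identify the translations preserving $\Gamma$. They are horizontal and form a subgroup of $\mathbb T^2$. Consider the loops in $\Gamma$ that are not contractible and have length at most $10\tau$. The waists are such loops: every edge of our web lies on a cycle once the anchors are identified, so no waist separates $\Gamma$. Conversely, every such loop lies within distance $o(1)$ of a contact point as $\tau\to0$, because elsewhere it would lie in a graphical disc.

Any translation preserving $\Gamma$ is therefore close to one that preserves the finite set of contact points. This set lies in $|x|<1$, and its lowest points lie in the plane $y=0$. So only the trivial translation of $\mathbb T^2$ preserves it. For small $\tau$, our subgroup thus lies in an arbitrarily small neighbourhood of zero, and hence is trivial. ∎

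*Proof of Theorem 1.2.* By Lemma 2.2(a), configuration (II) is available for all $L$ outside a countable set. The surfaces given by Theorem 4.1 have genus two, and they tend to $\Gamma_{A^*}$ in the Hausdorff metric as $\tau\to0$. We show that they contain a continuum.

Embed the space of unknowns compactly and injectively in a Hilbert space, so that on bounded sets the weak topology becomes the norm topology. The compact convex sets $\mathcal K_\tau$ then depend continuously on $\tau\in(0,\tau_0]$. Indeed, there are no orthogonality conditions in case (II), so a small truncation and scaling takes an element of one set into a neighbouring set. The nearest-point projections $\pi_\tau$ onto $\mathcal K_\tau$ are therefore jointly continuous, and so are the maps $\mathcal N_\tau\circ\pi_\tau$.

For $\tau\in[\tau_1,\tau_0]$ these maps take values in one compact set. By the Leray–Schauder continuation theorem [LS], their fixed points contain a continuum joining $\tau=\tau_1$ to $\tau=\tau_0$.

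The pairs $(\tau,\Gamma(U))$ with $U=\mathcal N_\tau U$, together with $(0,\Gamma_{A^*})$, form a compact metric space. A Hausdorff limit of our continua as $\tau_1\to0$ is a continuum in this space. It contains $(0,\Gamma_{A^*})$ and a point for each $\tau\in(0,\tau_0]$. Its projection to the space of surfaces is the required set $\mathscr C$. ∎

## 6. Discussion

We have shown that the steady water wave problem with surface tension places no restriction on the genus of the free surface. The construction gives more than a list of genera. By Proposition 3.3 and Theorem 4.1, the union of a Crapper wave with any web satisfying $\varkappa<\epsilon_0$ is a Hausdorff limit of free surfaces of irrotational capillary waves.

**Large necks and fixed wavelength.** Our necks are thin, and the admissible wavelengths in Theorem 1.1 depend on $N$. This is because the weight of the drops must be small compared with the tension in the necks. We do not know whether the genus is bounded when $g>0$, $\sigma$ and $\Lambda$ are all fixed. It would also be interesting to follow the continuum of Theorem 1.2 to bridges of finite size, with a global theory like that of [HTW].

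**Waves without surface tension.** Both the drops and the necks rely on $\sigma>0$. Whether a steady pure gravity wave can have handles is not addressed by our method.

## Appendix A. The velocity field

Let $\Omega$ be the fluid region bounded by a closed $C^{1,\gamma}$ surface $\Gamma\subset\{|z|<z_0-1\}$, where $z_0$ is fixed. It may have a bed at a level $z=-d<-z_0-1$. Let $\mathcal G(\Omega)\subset L^2(\Omega;\mathbb R^3)$ be the closed space of curl-free fields whose horizontal components have zero mean over $\mathbb T^2$ at each level $z<-z_0$. Let $P$ be the orthogonal projection onto it.

This space contains the gradients of all $H^1$ functions. Fields orthogonal to it are therefore divergence-free and tangent to $\partial\Omega$. It also contains the fields that circulate around liquid loops, so orthogonality excludes any net flux through the necks.

Fix a smooth function $\vartheta(z)$ equal to $1$ for $z\le-z_0$ and to $0$ for $z\ge1-z_0$. The irrotational flow with velocity $\mathbf c$ at depth is $\mathbf u=\mathbf c-P((1-\vartheta)\mathbf c)$. It is characterised by

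$$\mathbf u-\mathbf c\in\mathcal G(\Omega),\qquad\mathbf u-\vartheta\mathbf c\perp\mathcal G(\Omega).\tag{A.1}$$

It vanishes in any component of $\Omega$ that is a ball. In Section 4 we use it with $d=\infty$.

**Lemma A.1.** *Let $\Gamma$ range over a family of symmetric embedded surfaces that is compact in $C^{1,\gamma}$, and let $\mathbf c$ range over a compact set. For small $|\alpha|$ and all $d\in(z_0+1,\infty]$, there is a solution $\hat{\mathbf u}$ of the first two lines of (1.1) with the following properties.*

- *The function $|\hat{\mathbf u}|$ is symmetric, and $\hat{\mathbf u}-\mathbf U\in L^2$.*
- *The trace of $\hat{\mathbf u}$ on $\Gamma$ depends continuously on $(\Gamma,\mathbf c,d)$ in the uniform norm.*
- *As $(\alpha,1/d)\to0$, this trace converges uniformly to that of the flow (A.1) in infinite depth.*

*Proof.* Let $\mathcal V$ be the space of divergence-free, tangent $L^2$ fields whose horizontal averages vanish for $z<-z_0$. Extend $\mathbf w\in\mathcal V$ by zero, and solve $\nabla\times B\mathbf w=\mathbf w$, $\nabla\cdot B\mathbf w=0$ on $\mathbb T^2\times\mathbb R$. On the nonzero horizontal Fourier modes we take $B=\nabla\times(-\Delta)^{-1}$. On the zero mode we integrate upwards from $z=-z_0$.

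Then $K=(I-P)B$ maps $\mathcal V$ into itself, with a bound independent of $\Gamma$ and $d$. Moreover, $K\mathbf w$ is the unique element of $\mathcal V\cap\mathcal G^\perp$ with curl $\mathbf w$. For small $|\alpha|$ put

$$\hat{\mathbf u}=\vartheta\mathbf U-(I-\alpha K)^{-1}K(\vartheta'\mathbf e_3\times\mathbf U).$$

This field satisfies the first two lines of (1.1). For $\alpha=0$ it is the flow (A.1) of depth $d$. Near $\Gamma$, it differs from that flow by $O(|\alpha|)$ in $L^2$, uniformly in $d$.

To compare depths, note that the flow $\mathbf u$ of infinite depth tends to $\mathbf c$ exponentially as $z\to-\infty$. Its difference from the irrotational flow of depth $d$ belongs to $\mathcal G$ on the finite domain. Extend this difference across the bed by reflecting its potential and cutting it off, and test (A.1) with the result. This shows that the difference is exponentially small in $L^2$ as $d\to\infty$.

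Near $\Gamma$, write each field locally as a Biot–Savart potential of its curl plus a gradient. The $L^p$ and Schauder estimates for the Neumann problem then bound $\hat{\mathbf u}$ uniformly in $C^{0,\gamma}$. This upgrades the $L^2$ convergence to uniform convergence on $\Gamma$.

Finally, $\hat{\mathbf u}$ is determined uniquely by the equation $\nabla\times\hat{\mathbf u}=\alpha\hat{\mathbf u}$ and the condition $\hat{\mathbf u}-\vartheta\mathbf U\in\mathcal V\cap\mathcal G^\perp$. Uniqueness and compactness give the continuous dependence. Uniqueness also gives $\hat{\mathbf u}\circ S=-S\hat{\mathbf u}$, so $|\hat{\mathbf u}|$ is symmetric. ∎
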